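\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\T}{\mathcal T}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{Almost sure H\"older stability of an inverse problem for waves\\ with data on an arbitrary open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, at almost every medium of high but finite smoothness, the source to solution map of the wave equation on an arbitrary open set determines the potential, or the Riemannian metric, with H\"older stability. The observation time is optimal and nothing is assumed about the geodesics. An example shows that ``almost every'' cannot be replaced by ``every''.
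\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Let $n\ge2$. A \emph{medium} is a pair $(g,q)$ consisting of a Riemannian metric and a real potential on $\R^n$, both independent of time. Waves in this medium obey
\begin{equation}\label{wave}
\begin{cases}
(\p_t^2-\Delta_g+q)u=f&\text{in }(0,T)\times\R^n,\\
u_{|t=0}=\p_tu_{|t=0}=0&\text{in }\R^n.
\end{cases}
\end{equation}
Sources and receivers are confined to a nonempty open set $\omega$. The data is the \emph{source to solution map} $\Lambda_{g,q}f=u_{|(0,T)\times\omega}$, a bounded operator on $L^2((0,T)\times\omega)$. We want to recover the medium on a compact set $K$. A wave has to travel to each point of $K$ and back, so the optimal condition on the time is
\[
T>2\mathcal L_g(K,\omega),\qquad \mathcal L_g(K,\omega)=\sup_{x\in K}\dist_g(x,\omega).
\]
The published stability estimates for this problem, and for its variants with boundary or spectral data, fall into two groups.
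\begin{itemize}
\item When the measurements surround $K$ and the geodesic flow is well behaved, transmitted waves give H\"older stability \cite{Sun,SU,BD,AG}.
\item In general no ray leaving $\omega$ returns to it. Uniqueness still holds, by the Boundary Control method \cite{Bel,BK,KKL} and Tataru's unique continuation theorem \cite{Tat}, but the estimates obtained in this way are of $\log\log$ type. They are due to Bosi, Kurylev and Lassas \cite{BKL} and to Burago, Ivanov, Lassas and Lu \cite{BILL} for metrics, and to Filippas and Oksanen \cite{FOa,FOb} and Lu \cite{Lu} for potentials.
\end{itemize}

Our starting point is \cite{FOa}, where the modulus of continuity for \eqref{wave} is expressed through the cost of approximate controllability. This cost is exponential in general, so an argument based on it is not expected to give more than a logarithm. There are also genuine obstructions. Busch, Lassas, Oksanen and Salo \cite{BLOS} prove exponential instability for a potential hidden behind an obstacle, and general mechanisms of instability are described in \cite{KRS}.

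These results concern the worst medium in a ball of a function space. We show that a typical medium behaves differently. It sends a weak echo back to $\omega$ from each of its points, and these echoes suffice for H\"older stability.

\subsection{Main results and comments}

Let $C^m_b$ be the space of real functions on $\R^n$ with bounded continuous derivatives up to order $m$. We fix a smooth metric $g_0$ on $\R^n$ which is uniformly positive and bounded with all its derivatives. It may have conjugate points and trapped geodesics.

Our hypothesis on the medium is a polynomial lower bound for some of its local Fourier coefficients. Fix a nonzero $\chi\in C_0^\infty(B(0,1))$. For $y,\xi\in\R^n$, $L\in\mathbb N$ and $h>0$ put
\begin{equation}\label{test}
\psi(x)=\xi\cdot(x-y)+\frac L2\big(\xi\cdot(x-y)\big)^2,\qquad
w(x)=e^{i\psi(x)/h}\chi\Big(\frac{x-y}{h^{1/10}}\Big).
\end{equation}

\begin{definition}\label{rough}
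A function $V\in C_b^m$ is \emph{rough} if for all $L,R\in\mathbb N$ there is $h_0>0$ such that
\[
\Big|\int Vw\,dx\Big|\ge h^{m+4n+2}
\]
for all $h=2^{-j}\le h_0$ and all $y,\xi\in h\Z^n$ with $|y|,|\xi|\le R$.
\end{definition}

In the next two theorems $m\ge m_0$, where $m_0$ depends only on $n$. The nonempty open set $\omega$, the compact set $K$ and the number $M>0$ are arbitrary.

\begin{thm}[Recovery of the potential]\label{thmq}
Let $q\in C_b^m$ be rough and let $T>2\mathcal L_{g_0}(K,\omega)$. There is $C>0$ such that every $\tilde q\in C^m_b$ with $\|\tilde q\|_{C^m}\le M$ satisfies
\[
\|q-\tilde q\|_{L^\infty(K)}\le C\,\|\Lambda_{g_0,q}-\Lambda_{g_0,\tilde q}\|_{L^2\to L^2}^{1/(40m)}.
\]
\end{thm}

\begin{thm}[Recovery of the metric]\label{thmg}
Let $g=e^{2V}g_0$ with $V\in C_b^m$ rough, and let $T>2\mathcal L_g(K,\omega)$. There is $C>0$ with the following property. For every metric $\tilde g$ with $\|\tilde g\|_{C^m}\le M$ and $\tilde g\ge M^{-1}$, there is a $C^1$ embedding $\Phi$ of a neighborhood of $K$ into $\R^n$ such that
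\[
\|g-\Phi^*\tilde g\|_{L^\infty(K)}\le C\,\|\Lambda_{g,0}-\Lambda_{\tilde g,0}\|_{L^2\to L^2}^{1/(160m)}.
\]
\end{thm}

The competitors $\tilde q$ and $\tilde g$ need not be rough, and $\tilde g$ need not be conformal to $g_0$. The hypothesis on the true medium holds almost surely.

\begin{prop}\label{typical}
Let $V_0\in C_b^m$ and $m+n<s\le m+n+1$. Let $X_k,Y_k$, $k\in\Z^n$, be independent copies of an integrable real random variable with bounded density. Then, almost surely,
\[
V=V_0+\sum_{k\in\Z^n}(1+|k|^2)^{-s/2}\big(X_k\cos(k\cdot x)+Y_k\sin(k\cdot x)\big)
\]
belongs to $C_b^m$ and is rough. In particular, the rough functions are prevalent in $C_b^m$.
\end{prop}

Prevalence is the standard meaning of ``almost every'' in a Banach space \cite{HSY}: some compactly supported probability measure gives full mass to every translate of the set. Proposition~\ref{typical} also covers periodic Gaussian Mat\'ern fields with any mean in $C^m_b$, and arbitrarily small random perturbations of any given $V_0$. Thus H\"older stability holds at almost every potential, and at almost every metric of each smooth conformal class. For Euclidean $g_0$, the latter means almost every isotropic wave speed.

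Some hypothesis on the medium is necessary, already in the geometry of \cite[Theorem 1.2]{FOa}.

\begin{prop}\label{example}
Let $g_0$ be Euclidean, let $\omega\subset\{x_1<0\}$, let $K\subset\{x_1\ge1\}$ be a closed ball and let $T>0$. There are potentials $q_j\to q$ in $C_0^\infty(K)$, with $q_j\neq q$, such that
\[
\|\Lambda_{g_0,q}-\Lambda_{g_0,q_j}\|_{L^2\to L^2}=O\big(\|q-q_j\|_{L^\infty(K)}^k\big)\quad\text{for every }k.
\]
\end{prop}

In Theorem~\ref{thmq} the constant depends on $q$ only through $\|q\|_{C^m}$ and one of the thresholds $h_0$ of Definition~\ref{rough}. It is therefore uniform on sets of potentials of probability arbitrarily close to one. By Proposition~\ref{example} it cannot be uniform on balls of $C_b^m$. We have not optimized the exponents.

\medskip
The idea of the proof is as follows. We send a wave packet of wavelength $h$ along a minimizing geodesic to a point $x$, and listen along a second minimizing geodesic. Roughness produces an echo of size at least $h^{m+C}$, while multiple scattering contributes at most $h^{3m/2-C}$. A competitor has to reproduce this echo for every pair of geodesics. The arrival times then determine the metric. The potential shifts the phase of the echo by an amount of order $h$. This shift depends on the angle between the geodesics, so it cannot be compensated by a change of the scatterer. We never use the cost of approximate controllability. The Boundary Control method enters once, in qualitative form, in the proof of Theorem~\ref{thmg}.

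Several of the ingredients have a history. The microlocal analysis of singly scattered waves goes back to Beylkin \cite{Bey} and Rakesh \cite{Rak}. Finding a background from the consistency of reflections at different angles is the principle of seismic velocity analysis \cite{SC,SS}. Kurylev, Lassas and Uhlmann \cite{KLU} showed that broken geodesics determine a manifold of dimension at least three. For other benefits of randomness in imaging see \cite{BPZ,LPS}, and for frequency truncation of the coefficients of a wave equation see \cite{Smi}.

\section{Minimizing geodesics and unique continuation}\label{secgeo}

In this section $g$ and $\tilde g$ are uniformly positive metrics of class $C_b^k$, $k\ge4$, with distances $d$ and $\tilde d$.

\begin{definition}
A pair $(x,z)$ is \emph{regular} if $z\in\omega$, $0<d(x,z)<T/2$, and a minimizing geodesic from $x$ to $z$ remains minimizing slightly beyond $z$. We then denote by $v(x,z)$ the velocity at $x$ of the unit speed minimizing geodesic from $z$ to $x$.
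\end{definition}

We use the standard properties of the cut locus. The regular pairs form an open set, on which the minimizing geodesic is unique and $\exp_z^{-1}x$ is of class $C^{k-1}$. The map $z\mapsto v(x,z)$ into the unit sphere is open. Every point $x$ of $\Omega=\{d(\cdot,\omega)<T/2\}$ belongs to a regular pair: take $z\in\omega$ with $0<d(x,z)<T/2$ and move it slightly towards $x$.

The first lemma says that an echo comes from one point only.

\begin{lem}\label{cross}
Let $(x,z_1)$ and $(x,z_2)$ be regular. Put $\ell_j=d(x,z_j)$, $v_j=v(x,z_j)$ and $\gamma_j(s)=\exp_x(sv_j)$. If $v_1+v_2\ne0$, then $s=0$ is the only solution of $\gamma_1(s)=\gamma_2(-s)$ in $[-\ell_1,\ell_2]$.
\end{lem}

\begin{proof}
Suppose that $s>0$ is a solution. The curves $\gamma_1(\cdot)$ and $\gamma_2(-\,\cdot)$ on $[0,s]$ have the same endpoints and the same length, and the second is the unique minimizer between these endpoints. Hence they coincide and $v_1=-v_2$. The case $s<0$ is symmetric.
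\end{proof}

For a $g$-regular pair $(x,z)$ we follow the $\tilde g$-geodesic with the same initial velocity at $z$, and define
\[
\Gamma(x,z,s)=\widetilde{\exp}_z\Big(\Big(1+\frac{s}{d(x,z)}\Big)\exp_z^{-1}x\Big),\qquad
F=\Gamma_{|s=0},\qquad \tilde v=\p_s\Gamma_{|s=0}.
\]
A family of geodesics $c$ defined on $[0,1]$ satisfies the first variation formula $d(|\dot c|^2/2)=\langle\dot c(1),dc(1)\rangle-\langle\dot c(0),dc(0)\rangle$. We write it for both metrics and subtract. On compact sets of regular pairs, and for $\tilde g$ in a bounded set, this gives
\begin{equation}\label{gauss}
\tilde g(\tilde v,dF)=g(v,dx)+O(e),\qquad |\tilde v|_{\tilde g}=1+O(e).
\end{equation}
Here $e=|g-\tilde g|(z)+|\nabla(g-\tilde g)|(z)$, and the differentials are taken in $(x,z)$.

Write $u^f$ for the solution of \eqref{wave} with $q=0$. The following is the dual form of Tataru's theorem \cite{Tat}. See \cite{KKL} for the duality argument and \cite{BKL16} for unique continuation with $C^4$ metrics.

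\begin{thm}[Approximate controllability]\label{control}
Let $B\subset\R^n$ be open and $0<s\le T/2$. The functions $u^f(T/2)$ with $f\in C_0^\infty((T/2-s,T/2)\times B)$ form a dense subspace of $L^2(\{d(\cdot,B)<s\})$.
\end{thm}

The next lemma is a version of the uniqueness theorem of Belishev and Kurylev \cite{BK}. We prove it in the form that we need.

\begin{lem}\label{qual}
Suppose that $g=\tilde g$ on $\omega$ and $\Lambda_{g,0}=\Lambda_{\tilde g,0}$. Then there is an isometry $\Phi_0$ of $(\Omega,g)$ onto an open subset of $(\R^n,\tilde g)$ such that $F(x,z)=\Phi_0(x)$ for every regular pair. Moreover, $(\Phi_0(x),z)$ is $\tilde g$-regular, with minimizing geodesic $\Gamma(x,z,\cdot)$.
\end{lem}

\begin{proof}
The function $W(t,s)=(u^f(t),u^{f'}(s))_{L^2(dV_g)}$ has zero Cauchy data at $t=0$, and $(\p_t^2-\p_s^2)W$ is expressed through $\Lambda_{g,0}$ and $g_{|\omega}$. Hence $W(T/2,T/2)$ is the same for the two metrics. This is the Blagove\v s\v censkii identity, see \cite[Lemma 3.2]{FOa}.

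By Theorem~\ref{control}, the map $u^f(T/2)\mapsto\tilde u^f(T/2)$ extends to a unitary operator from $L^2(\Omega)$ onto $L^2(\tilde\Omega)$. Taking for $B$ small geodesic balls, we see that it maps $L^2(\{d(\cdot,z)<s\})$ onto $L^2(\{\tilde d(\cdot,z)<s\})$ for $z\in\omega$ and $s\le T/2$. It therefore conjugates multiplication by $r_z=\min(d(\cdot,z),T/2)$ to multiplication by $\tilde r_z$. So any finite family of the $r_z$ has the same joint spectrum, that is, the same closed range, as the corresponding family of the $\tilde r_z$. Closed balls are compact, so for each $x\in\Omega$ there is a point $\Phi_0(x)$ with $\tilde r_z(\Phi_0(x))=r_z(x)$ for all $z\in\omega$.

Let $(x,z)$ be regular, and continue the minimizing geodesic from $x$ slightly beyond $z$ to a point $z'\in\omega$. Then
\[
\tilde d(z',\Phi_0(x))=\tilde d(z',z)+\tilde d(z,\Phi_0(x)).
\]
Hence the segment from $z'$ to $z$ extends to a minimizing $\tilde g$-geodesic ending at $\Phi_0(x)$. This proves that $F(x,z)=\Phi_0(x)$, as well as the last assertion. The same argument with $g$ in place of $\tilde g$ shows that the numbers $r_z(x)$ determine $x$, so $\Phi_0$ is injective.

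Finally, identify vectors and covectors through the metrics. By \eqref{gauss}, the transpose of $d\Phi_0(x)$ maps the unit covector $\tilde v(x,z)$ to $v(x,z)$, and the latter fills an open subset of the unit sphere. Thus $d\Phi_0(x)$ is an isometry.
\end{proof}

\section{Proof of the stability estimates}

We enlarge $M$ so that all media satisfy $\|g\|_{C^m}+\|q\|_{C^m}\le M$ and $g\ge M^{-1}$. Put
\[
\delta=\tfrac1{10},\qquad N=4n+4,
\]
and assume that $m\ge2N+14$, so that $h^{3m/2-5}\le h^{m+N+2}$. The parameter $h=2^{-j}$ is small. Constants are uniform with respect to $h$, to the media, and to parameters ranging over compact sets. Unlabelled norms and inner products of functions are those of $L^2(dx)$, and $H_h^2$ is the Sobolev space defined with the derivatives $hD=-ih\p$.

We use the self-adjoint operator
\[
A=|g|^{1/4}(-\Delta_g+q)|g|^{-1/4}=-\p_ig^{ij}\p_j+q+q_g,
\]
where $q_g$ involves two derivatives of $g$. Set $P=h^2A/2$ and $U(t)=e^{-itP/h}$. The associated classical flow $\mathcal G_t$ is the Hamiltonian flow of $|\xi|_g^2/2$.

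Fix a radial $\beta\in C_0^\infty(B(0,2);[0,1])$ equal to $1$ on $B(0,1)$, and put $V^\flat=\beta(h^{3/4}D)V$. We smooth a medium by applying $\flat$ to its coefficients, except that $(g_0,V)$ is replaced by $(g_0,V^\flat)$ and $(e^{2V}g_0,0)$ by $(e^{2V^\flat}g_0,0)$. This defines $g^\flat$, $P^\flat$ and $U^\flat$. The remainder $P^\sharp=P-P^\flat$ satisfies
\begin{equation}\label{sharp}
\|P^\sharp\|_{H_h^2\to L^2}\le Ch^{3(m-2)/4}.
\end{equation}
The coefficients of $P^\flat$ and their derivatives of order at most two lie in the class $\mathcal S$ of functions with $|\p^\alpha c|\le C_\alpha h^{-3|\alpha|/4}$ for all $\alpha$.

\subsection{Concentrated waves}

Given $\rho=(x_0,\xi_0)$, let $Z_1,\dots,Z_{2n}$ be the components of $(x-x_0,hD-\xi_0)$, and put
\[
N_k(u)=\sum_{j\le k}\ \sum_{i_1,\dots,i_j}h^{-\delta j}\|Z_{i_1}\cdots Z_{i_j}u\|.
\]
We say that $u=u_h$ is \emph{concentrated at $\rho$} if $N_k(u)\le C_k$ for all $k$. This property is unchanged if $\rho$ moves by $O(h^\delta)$. It is preserved by $hD$, and also by multiplication by $c\in\mathcal S$, since each commutator of $c$ with $hD$ gains $h^{1/4}\le h^\delta$. A concentrated function is $O(h^\infty)$ in $H_h^2$ outside $B(x_0,h^{\delta/2}/3)$.

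Suppose that $|\xi_0|_g=\nu+O(h)$, and let $Q=2P^\flat-\nu^2$. Taylor's formula gives
\begin{equation}\label{form}
Q=\sum_lL_lZ_l+hL_0,
\end{equation}
where the $L_l$ are of order at most one in $hD$, with coefficients in $\mathcal S$. Hence, for $f$ concentrated at $\rho$,
\begin{equation}\label{energy}
N_k(Q^jf)\le C_{k,j}h^{\delta j}\quad\text{for all }k,j.
\end{equation}

\begin{lem}\label{prop}
If $f$ is concentrated at $\rho$, then $U^\flat(t)f$ is concentrated at $\mathcal G_t(\rho)$, uniformly for $|t|\le T$.
\end{lem}

\begin{proof}
We center $Z$ and $N_k$ on the trajectory of $\rho$ for the metric $g^\flat$, which stays within $O(h)$ of $\mathcal G_t(\rho)$. By Hamilton's equations and Taylor's formula, each operator $\p_tZ_j+\frac ih[P^\flat,Z_j]$ has the form of the right hand side of \eqref{form}. Therefore $u=U^\flat(t)f$ satisfies
\[
\Big|\frac d{dt}N_k(u)\Big|\le C_k\sum_{|\alpha|\le2}N_k((hD)^\alpha u)\le C_k\big(N_k(u)+N_k(Qu)\big).
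\]
For $k=0$ the last inequality is elliptic regularity. It follows for all $k$ by induction, because $[Q,Z_j]$ is $h$ times an operator of order two with coefficients in $\mathcal S$.

The same differential inequality holds for each $u_j=Q^ju=U^\flat(t)Q^jf$. The group $U^\flat(t)$ is uniformly bounded on the Schwartz space with seminorms $\|x^\alpha(hD)^{\alpha'}\cdot\|$. Indeed, it commutes with the powers of $P^\flat$, which control the derivatives, and the powers of $x$ follow by induction since $\frac ih[P^\flat,x]$ has order one. So \eqref{energy} implies $N_k(u_k(t))\le C_k$. Gronwall's lemma now bounds $N_k(u_j(t))$ successively for $j=k-1,\dots,0$.
\end{proof}

\subsection{Stable recovery of the echoes}

Consider two media whose maps $\Lambda=\Lambda_{g,q}$ and $\tilde\Lambda=\Lambda_{\tilde g,\tilde q}$ satisfy
\begin{equation}\label{data}
\|\Lambda-\tilde\Lambda\|_{L^2\to L^2}\le\ve\le h^{2m}.
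\end{equation}
We first observe that, for $m_0$ large and any $\omega'\Subset\omega$,
\begin{equation}\label{onomega}
\|g-\tilde g\|_{C^1(\omega')}+\|q-\tilde q\|_{C^1(\omega')}\le C\ve^{4/5}.
\end{equation}
To see this, let $\Box$ and $\tilde\Box$ be the operators in \eqref{wave}, and let $u\in C_0^\infty((0,T)\times\omega)$. Then $\Lambda\Box u=u$, so $(\tilde\Box-\Box)u=\tilde\Box(\Lambda-\tilde\Lambda)\Box u$ is $O(\ve)$ in $H^{-2}_{\rm loc}$. Take $u$ equal, near $\overline{\omega'}$, to a function of $t$ times a polynomial in $x$ of degree at most two. It follows that all coefficients of $\tilde\Box-\Box$ are $O(\ve)$ in $H^{-2}$ near $\overline{\omega'}$. Interpolation with the $C^m$ bounds gives \eqref{onomega}.

Let $f_\pm$ be concentrated at points $(z_\pm,\zeta_\pm)$, and let $t_\pm>0$. The corresponding \emph{echo} is the number
\[
E=\big(U(t_-+t_+)f_-,f_+\big).
\]
We write $\tilde E$ for the echo of the same $f_\pm$ in the second medium.

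\begin{lem}\label{stable}
Assume \eqref{data}. Suppose that $z_\pm$ lie in a compact subset of $\omega$, that $|\zeta_\pm|_g=\nu\in[1,2]$, and that $\nu(t_-+t_+)$ lies in a compact subset of $(0,T)$. Then $E-\tilde E=O(h^{m+N+2})$.
\end{lem}

\begin{proof}
Up to $O(h^\infty)$, we may cut off $f_\pm$ to a set $\omega'\Subset\omega$. Let $S(s)=\sin(s\sqrt A)/\sqrt A$ and $\sigma(s)=((S(s)-\tilde S(s))f_-,f_+)$. Apply \eqref{data} to a source which is constant in time, and use \eqref{onomega} for the factors $|g|^{\pm1/4}$. We find that the primitive of $\sigma$ vanishing at $0$ is $O(\ve^{4/5})$ in $L^2(0,T)$. Hence
\begin{equation}\label{tested}
\Big|\int k\sigma\,ds\Big|\le C\ve^{4/5}\|k'\|_{L^\infty},\qquad k\in C_0^\infty(0,T).
\end{equation}

Put $t=t_-+t_+$ and $H(\lambda)=\vartheta(h\lambda-\nu)e^{-ith\lambda^2/2}$, where $\vartheta$ is a cutoff with small support, equal to $1$ near $0$. For $\lambda>0$ we have
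\[
H(\lambda)=\int_0^\infty k_1(s)\frac{\sin s\lambda}\lambda\,ds,\qquad
k_1(s)=\frac2\pi\int_0^\infty\lambda H(\lambda)\sin(s\lambda)\,d\lambda.
\]
By nonstationary phase, $k_1=O(h^\infty(1+s)^{-\infty})$ outside a small neighborhood of $s=t\nu$. Multiplying $k_1$ by a cutoff, we obtain $k\in C_0^\infty(0,T)$ with $k=O(h^{-2})$ and $k'=O(h^{-3})$.

The operator $\int kS\,ds-U(t)$ is a function of $A$ of norm $O(h^{-2})$. It is $O(h^\infty)$ on the range of the spectral projector $\Pi$ of $2P$ onto a small fixed neighborhood of $\nu^2$. Moreover,
\[
(1-\Pi)Q^jf_\pm=(2P-\nu^2)^{-1}(1-\Pi)\big(Q^{j+1}f_\pm+2P^\sharp Q^jf_\pm\big).
\]
Iterating this identity, and using \eqref{sharp} and \eqref{energy}, we get $\|(1-\Pi)f_\pm\|\le Ch^{3(m-2)/4}$. Consequently
\[
E=\int k(s)(S(s)f_-,f_+)\,ds+O(h^{3m/2-5}).
\]
The same holds for $\tilde E$, since $|\zeta_\pm|_{\tilde g}=\nu+O(h)$. We conclude with \eqref{tested}.
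\end{proof}

We next expand the echo. For $s\in[-t_-,t_+]$ put
\[
u_\pm(s)=U^\flat(s\mp t_\pm)f_\pm,\qquad (x_\pm(s),\xi_\pm(s))=\mathcal G_{s\mp t_\pm}(z_\pm,\zeta_\pm).
\]

\begin{lem}\label{born}
We have
\begin{equation}\label{bornf}
E=(u_-(0),u_+(0))-\frac ih\int_{-t_-}^{t_+}\big(P^\sharp u_-(s),u_+(s)\big)\,ds+O(h^{m+N+2}).
\end{equation}
If $|x_-(s)-x_+(s)|\ge h^{\delta/2}$ for all $s\in[-t_-,t_+]$, then $E=O(h^{m+N+2})$.
\end{lem}

\begin{proof}
By Duhamel's formula, \eqref{bornf} holds without remainder if $u_+(s)$ is replaced in the integral by $U(s-t_+)f_+$. By Duhamel's formula again, these two functions differ by $O(h^{-1}\sup_s\|P^\sharp u_+(s)\|)$. So the remainder is $O(h^{3m/2-5})$ by \eqref{sharp}. The second assertion follows from Lemma~\ref{prop}, since $P^\sharp$ is a differential operator.
\end{proof}

\subsection{Geometric optics solutions}

We now compute the echo in the medium $(g_0,V)$, which we call the \emph{potential case}, and in the medium $(e^{2V}g_0,0)$, the \emph{metric case}. For the moment $V\in C^m_b$ need not be rough.

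A \emph{configuration} consists of two regular pairs $(x_0,z_-)$ and $(x_0,z_+)$ with $v(x_0,z_-)+v(x_0,z_+)\ne0$, and of a speed $\nu\in[1,2]$. Identifying vectors and covectors through $g$, we set
\[
\xi_\pm=\mp\nu\,v(x_0,z_\pm),\qquad t_\pm=d(x_0,z_\pm)/\nu,\qquad (z_\pm,\zeta_\pm)=\mathcal G_{\pm t_\pm}(x_0,\xi_\pm).
\]
Configurations will range over a compact set, so Lemma~\ref{stable} applies to them. We choose $y,\xi\in h\Z^n$ within $O(h)$ of $x_0$ and $\xi_--\xi_+\ne0$, and define $\psi$ and $w$ by \eqref{test}. We also put $V^\natural=(1-\beta(hD/c_0))V$, with $c_0$ small compared to the lower bound of $|\xi|$. Then
\begin{equation}\label{natural}
\|V^\natural\|_{L^\infty}\le Ch^m,\qquad \int V^\natural w\,dx=\int Vw\,dx+O(h^\infty).
\end{equation}

All expansions below stop at an order depending only on $n$, and so they use a number of derivatives depending only on $n$. We write $m'=m-c(n)$, where $c(n)$ may increase finitely many times, and we choose $m_0$ large enough for this. An \emph{amplitude} is a function supported in $B(y,3h^\delta)$ with $|\p^\alpha a|\le Ch^{-\delta|\alpha|}$ for $|\alpha|\le m'$. The differential operators acting on amplitudes have coefficients bounded in $C^{m'}$.

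\begin{prop}\label{optics}
Let $L$ be large enough. For each configuration there are real phases $\psi_\pm$, bounded in $C^{m'}$ near $y$, with $\psi_--\psi_+=\psi$ and $d\psi_\pm(y)=\xi_\pm+O(h)$, and finitely many bidifferential operators $\B_l$ of order at most $2l$, with the following property. Let $a_\pm$ be amplitudes. Suppose that $u_\pm(0)$ is concentrated at $(x_0,\xi_\pm)$ and that
\begin{equation}\label{wkb}
u_\pm(0)=e^{i\psi_\pm/h}a_\pm+O_{H_h^2}(h^{N+1}).
\end{equation}
Then
\begin{equation}\label{echo}
E=h^{r}\Big(\int V^\natural e^{i\psi/h}\sum_{l\ge0}h^l\B_l(a_-,\bar a_+)\,dx+O(h^{m+N})\Big),
\end{equation}
where $r=3/2$ in the potential case and $r=-1/2$ in the metric case. The leading term is $\B_0(a_-,\bar a_+)=b_0a_-\bar a_+$ with $|b_0|\ge C^{-1}$. In the potential case $\psi_\pm$, $\B_0$ and $\B_1$ do not depend on $V$.
\end{prop}

Functions $f_\pm$ satisfying these hypotheses exist for any amplitudes. We apply $\beta((hD-\xi_\pm)/(C_1h^\delta))$ to $e^{i\psi_\pm/h}a_\pm$, with $C_1$ large, and then propagate by $U^\flat(\pm t_\pm)$. The cutoff gives concentration, and \eqref{wkb} follows by nonstationary phase.

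\begin{proof}
\emph{The phases.} Put $\eta=(\xi_-+\xi_+)/2$, so that $\langle\xi,\eta\rangle=O(h)$. Here and below, inner products and covariant derivatives refer to $g^\flat$. Near $y$ we solve the transport equation $\langle d\psi,d\varphi\rangle=0$, with $\varphi=\eta\cdot(x-y)$ on the hyperplane $\xi\cdot(x-y)=0$. We set $\psi_\pm=\varphi\mp\psi/2$. Then
\[
|d\psi_-|^2=|d\psi_+|^2=|d\varphi|^2+|d\psi|^2/4.
\]
Let $\Psi_\pm(s,x)$ be the local solutions of $\p_s\Psi_\pm+|d_x\Psi_\pm|^2/2=0$ with initial values $\psi_\pm$, and put $\Psi=\Psi_--\Psi_+$. At $s=0$ we have $\Psi=\psi$, $\p_s\Psi=0$ and
\[
\p_s^2\Psi=\tfrac12\big\langle d\psi,d|d\psi_\pm|^2\big\rangle=\tfrac14\nabla^2\psi(\nabla\psi,\nabla\psi)-\nabla^2\psi(\nabla\varphi,\nabla\varphi),
\]
where we differentiated the transport equation. At $x=y$ this equals $L|\xi|^4/4+O(1)$, with an error bounded independently of $L$ for small $h$. We fix $L$ so that it is at least $2$. There is then a small $t_0\in(0,\min t_\pm)$ such that $\p_s^2\Psi\ge1$ for $|s|\le t_0$ and $x$ in a fixed neighborhood of $y$. We also arrange that, for $|s|\le t_0$, the points $x_\pm(s)$ stay well inside this neighborhood and $|\xi_-(s)-\xi_+(s)|\ge5c_0$.

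\emph{Reduction to a local integral.} The first term of \eqref{bornf} is $O(h^\infty)$ because $\xi_-\ne\xi_+$. By Lemma~\ref{cross} and compactness, $|x_-(s)-x_+(s)|\ge C^{-1}$ for $|s|\ge t_0/2$. We may thus insert in the integral a cutoff $\chi_0\in C_0^\infty(-t_0,t_0)$ equal to $1$ on $[-t_0/2,t_0/2]$. Next, we have
\[
(P^\sharp u_-,u_+)=\int(V-V^\flat)\,\mathfrak b\,dx+O(h^{3(m-2)/2}),
\]
where $\mathfrak b=h^2u_-\bar u_+/2$ in the potential case. In the metric case the quadratic form of $A$ is $\int g^{ij}X_iu\,X_j\bar u\,dx$, with $X_j=\p_j-\p_j\log|g|^{1/4}$. Linearizing it in $V$ at $V^\flat$ gives
\[
\mathfrak b=h^2\Big(-g^{ij}X_iu_-X_j\bar u_++\frac n4\p_i\big(g^{ij}(u_-X_j\bar u_++\bar u_+X_ju_-)\big)\Big),
\]
with coefficients evaluated at $g^\flat$. The principal symbol of this expression at $(\xi_-,\xi_+)$ is, up to $O(h)$,
\begin{equation}\label{symbol}
-\langle\xi_-,\xi_+\rangle-\frac n4|\xi_--\xi_+|^2=-\nu^2-\frac{n-2}4|\xi_--\xi_+|^2\le-1.
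\end{equation}
In both cases Lemma~\ref{prop} and the Leibniz rule give
\[
\|(hD-\xi_-(s)+\xi_+(s))^\alpha\mathfrak b\|_{L^1}\le C_\alpha h^{\delta|\alpha|}\quad\text{for all }\alpha.
\]
The bounded function $V-V^\flat-V^\natural$ has frequencies at most $2c_0/h$, so its pairing with $\mathfrak b$ is $O(h^\infty)$. We have shown that
\[
E=-\frac ih\int V^\natural(x)\int\chi_0(s)\,\mathfrak b(s,x)\,ds\,dx+O(h^{m+N+2}).
\]

\emph{Stationary phase.} As $V^\natural=O(h^m)$, it now suffices to know $u_\pm$ up to $O_{H^2_h}(h^{N+1})$. For $|s|\le t_0$ the WKB construction gives, to this accuracy,
\[
u_\pm=e^{i\Psi_\pm/h}\sum_l h^la_{\pm,l}.
\]
Here $a_{\pm,l}$ is obtained from $a_\pm$ by a differential operator of order $2l$ and transport along the rays. At $s=0$ we have $a_{\pm,0}=a_\pm$, and $a_{\pm,l}=0$ for $l\ge1$. For each $x$, the only critical point of $\Psi(\cdot,x)$ is $s=0$, and it is nondegenerate. The stationary phase expansion in $s$ gains $h^{1-2\delta}$ at each order and yields \eqref{echo}. The lower bound for $b_0$ is clear in the potential case and follows from \eqref{symbol} in the metric case. In the potential case, $V$ first appears in $a_{\pm,1}$, which vanishes at $s=0$. It therefore does not appear in $\B_0$ or $\B_1$.
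\end{proof}

From now on we fix $a_+$ equal to $1$ on $B(y,2h^\delta)$, and we take $a_-=a$ supported in $B(y,h^\delta)$. The sum in \eqref{echo} becomes $\T a$, where
\begin{equation}\label{series}
\T=\sum_{l\ge0}h^l\T_l,\qquad \operatorname{ord}\T_l\le2l,
\end{equation}
and $\T_0=b_0$. On amplitudes, $h^l\T_l$ has size $h^{(1-2\delta)l}$. Modulo errors $O(h^N)$, finite sums of the form \eqref{series} can therefore be composed, and they can be inverted when $\T_0$ is bounded away from zero.

\subsection{From echoes to the potential}

\begin{proof}[Proof of Theorem~\ref{main}]
\makeatletter\def\@currentlabel{\ref{thmq}}\makeatother\label{main}%
Put $p=q-\tilde q$. It suffices to show that \eqref{data} implies $|p|\le Ch^{\delta/2}$ on $K$ for small $h$. The theorem then follows by taking $h$ as small as \eqref{data} allows, and by enlarging $C$ if the data are far apart. By compactness we may work near one point $x_*\in K$.

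Choose a regular pair $(x_*,z_*)$, and let $\ell=d(x_*,z_*)$ and $\theta_*=-v(x_*,z_*)$. For $(x,\theta)$ near $(x_*,\theta_*)$ in the unit sphere bundle, the pair $(x,\exp_x(\ell\theta))$ is regular and at distance $\ell$. Define
\[
I(x,\theta)=\int_0^\ell p(\exp_x(s\theta))\,ds.
\]
Take $(x_0,\theta)$ near $(x_*,\theta_*)$ and a unit vector $\theta^\perp$ orthogonal to $\theta$. For small $\alpha$ put $\theta_\alpha=\theta\cos\alpha+\theta^\perp\sin\alpha$, and consider the configuration
\[
z_\pm=\exp_{x_0}(\ell\theta_{\pm\alpha}),\qquad \nu=1/\cos\alpha.
\]
It has $\xi_--\xi_+=-2\theta$. We may therefore use the same $y$, $\psi$ and $w$ for all $\alpha$.

\emph{Comparison of the two media.} Choose $f_\pm$ so that \eqref{wkb} holds in the medium $(g_0,\tilde q)$. In the medium $(g_0,q)$ the same $f_\pm$ give
\[
u_\pm(0)=U^\flat(\mp t_\pm)\tilde U^\flat(\pm t_\pm)\tilde u_\pm(0).
\]
Let $U_0$ be the group of the smooth medium $(g_0,0)$. The Dyson series expands $U^\flat(t)\tilde U^\flat(-t)$ in powers of $h$. Its coefficients are time integrals of products of the operators $U_0(s)q^\flat U_0(-s)$ and $U_0(s)\tilde q^\flat U_0(-s)$, and it begins with
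\[
1-\frac{ih}2\int_0^tU_0(s)\,p^\flat\,U_0(-s)\,ds.
\]
By Egorov's theorem \cite[Chapter 11]{Zw}, these operators are pseudodifferential on compact subsets of phase space. This holds up to any fixed power of $h$, with errors controlled by finitely many derivatives of $q^\flat$ and $\tilde q^\flat$. The principal symbol of the displayed integrand is $p^\flat\circ\mathcal G_{-s}$.

It follows that $u_\pm(0)$ also satisfies \eqref{wkb}, with $a_\pm$ replaced by $S_\pm a_\pm$. Here $S_\pm=1\pm ihJ_\pm+\cdots$ has the form \eqref{series}, and the $J_\pm$ are real functions, bounded in $C^{m'}$, with
\[
J_\pm(y)=\tfrac12\cos\alpha\,I(x_0,\theta_{\pm\alpha})+O(h).
\]
Let $\T$ and $\tilde\T$ be the resulting operators \eqref{series} in the two media. By the last assertion of Proposition~\ref{optics}, their leading terms agree and $\T_1=\tilde\T_1-i(J_-+J_+)b_0$. Hence
\[
R_\alpha:=\T\tilde\T^{-1}=1-ihJ_\alpha+\sum_{l\ge2}h^lR_{\alpha,l},\qquad J_\alpha=J_-+J_+,
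\]
again has the form \eqref{series}. Given an amplitude $b$ supported in $B(y,h^\delta)$, take $a=\tilde\T^{-1}b$. Lemma~\ref{stable} and \eqref{echo} give
\[
\int q^\natural e^{i\psi/h}R_\alpha b\,dx=\int\tilde q^\natural e^{i\psi/h}b\,dx+O(h^{m+N}).
\]
The integral on the right does not depend on $\alpha$. Subtracting the case $\alpha=0$, we obtain
\begin{equation}\label{semblance}
\int q^\natural e^{i\psi/h}(R_\alpha-R_0)b\,dx=O(h^{m+N}).
\end{equation}

\emph{Use of roughness.} Put $J=J_\alpha-J_0$. We claim that $|J(y)|\le Ch^\delta$. Otherwise $|J|\ge h^\delta$ on $B(y,h^\delta)$, and multiplication by $h^\delta/J$ preserves the amplitudes supported there. We can then write
\[
R_\alpha-R_0=-ihJ(1+\mathcal R),
\]
where $\mathcal R$ has size $h^{1-5\delta}=h^{1/2}$ on amplitudes. A finite Neumann series gives an amplitude $b$ with
\[
(R_\alpha-R_0)b=h^{1+\delta}\chi\big(h^{-\delta}(x-y)\big)+O(h^N).
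\]
By \eqref{natural} and \eqref{semblance} we get $|\int qw\,dx|\le Ch^{m+N-1-\delta}$. For small $h$ this contradicts the roughness of $q$, and the claim follows. In other words,
\begin{equation}\label{angles}
\cos\alpha\,\big(I(x_0,\theta_{-\alpha})+I(x_0,\theta_\alpha)\big)=2I(x_0,\theta)+O(h^\delta).
\end{equation}

\emph{Recovery of $p$.} Fix a small $\alpha>0$, and write $I_k=I(x_0,\theta_{k\alpha})$ and $c=\cos\alpha$. We apply \eqref{angles} with angle $\alpha$ about $\theta_{-\alpha}$, $\theta$ and $\theta_\alpha$, and with angle $2\alpha$ about $\theta$. Modulo $O(h^\delta)$, we get
\[
c(I_{k-1}+I_{k+1})=2I_k\quad(k=-1,0,1),\qquad (2c^2-1)(I_{-2}+I_2)=2I_0.
\]
The first three relations give $I_{-2}+I_2=(4c^{-2}-2)I_0$. The last one becomes $4c^{-2}(1-c^2)^2I_0=O(h^\delta)$. Thus $I=O(h^\delta)$ in a fixed neighborhood of $(x_*,\theta_*)$.

The derivative of $I$ along the geodesic flow is $p(\exp_x(\ell\theta))-p(x)$, and the second derivative is bounded. A difference quotient with step $h^{\delta/2}$ shows that the first derivative is $O(h^{\delta/2})$. Since $p(\exp_x(\ell\theta))=O(h)$ by \eqref{onomega}, we conclude that $p(x)=O(h^{\delta/2})$ near $x_*$.
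\end{proof}

\subsection{From echoes to the metric}

\begin{proof}[Proof of Theorem~\ref{thmg}]
If the data coincide, the result follows from \eqref{onomega} and Lemma~\ref{qual}. If they are far apart, we take $\Phi$ to be the identity. Arguing by contradiction, it is enough to prove the estimate along a subsequence of any sequence of competitors $\tilde g$ for which $0<\ve=\|\Lambda_{g,0}-\Lambda_{\tilde g,0}\|\to0$.

We may assume that $\tilde g$ converges in $C^{m-1}_{\rm loc}$. Solutions of \eqref{wave} depend continuously on the metric, so by \eqref{onomega} the limit satisfies the hypotheses of Lemma~\ref{qual}. With the notation of Section~\ref{secgeo}, it follows that
\begin{equation}\label{limit}
F(x,z)\to\Phi_0(x),\qquad \tilde v(x,z)\to d\Phi_0(x)\,v(x,z)
\end{equation}
in $C^2$ on compact sets of regular pairs. Let $h$ be the smallest dyadic number satisfying \eqref{data}, and put $\mu=h^{\delta/2}$. We cover $K$ by finitely many balls $X_a$, and choose balls $Y_a$ with centers $z_a$, so that $\overline{X_a}\times\overline{Y_a}$ consists of regular pairs.

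\emph{The geodesics of $\tilde g$ almost meet.} Let $x\in X_a\cap X_b$, $z_-\in Y_a$ and $z_+\in Y_b$. Write $v_\pm=v(x,z_\pm)$ and $\tilde v_\pm=\tilde v(x,z_\pm)$, and assume that $|v_-+v_+|$ is bounded below by a fixed positive constant. Consider this configuration with $\nu=1$, and take the amplitude $\T^{-1}\chi(h^{-\delta}(\cdot-y))$. By \eqref{natural}, \eqref{echo} and the roughness of $V$,
\[
|E|\ge\tfrac12h^{m+4n+3/2}.
\]
By Lemma~\ref{stable}, $\tilde E$ cannot be $O(h^{m+N+2})$. We apply Lemma~\ref{born} to the second medium. By \eqref{onomega}, its two trajectories are $\Gamma(x,z_-,s)$ and $\Gamma(x,z_+,-s)$, up to $O(h)$. So there is $s\in[-t_-,t_+]$ with
\[
|\Gamma(x,z_-,s)-\Gamma(x,z_+,-s)|\le C\mu.
\]
By Lemma~\ref{qual}, Lemma~\ref{cross} applies to the limit metric. By compactness, $s$ therefore tends to $0$ along the sequence, uniformly in $(x,z_-,z_+)$.

Put $D=F(x,z_+)-F(x,z_-)$. Taylor's formula gives $D=s(\tilde v_-+\tilde v_+)+O(s^2+\mu)$. By \eqref{limit}, $|\tilde v_-+\tilde v_+|$ is bounded below. Hence $|s|\le C(|D|+\mu)$ and
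\begin{equation}\label{meet}
\dist\big(D,\R(\tilde v_-+\tilde v_+)\big)\le C(|D|^2+\mu).
\end{equation}

\emph{Local almost isometries.} Take $a=b$ and $|z_--z_+|\le\mu^{1/2}$. Then $|D|\le C\mu^{1/2}$, and \eqref{gauss} gives $\tilde g(\tilde v_-,D)=O(\mu)$. Since $\tilde g(\tilde v_-,\tilde v_-+\tilde v_+)$ is close to $2$, estimate \eqref{meet} improves the bound on $D$ to $|D|\le C\mu$. Put $\Phi_a=F(\cdot,z_a)$. Dividing the segment from $z_a$ to $z$ into $O(\mu^{-1/2})$ such steps, we get
\begin{equation}\label{focus}
|F(x,z)-\Phi_a(x)|\le C\mu^{1/2},\qquad x\in X_a,\ z\in Y_a.
\end{equation}
Interpolation with the $C^2$ bounds gives $|d_xF-d\Phi_a|\le C\mu^{1/4}$.

By \eqref{gauss}, the transpose of $d\Phi_a(x)$ maps the covector $\tilde v(x,z)$ to $v(x,z)+O(\mu^{1/4})$. By \eqref{limit}, its inverse is bounded. The dual metric of $\Phi_a^*\tilde g$ therefore takes the value $1+O(\mu^{1/4})$ on the covectors $v(x,z)$, $z\in Y_a$. These contain a cap of fixed size of the unit sphere, and a quadratic form is controlled by its values on such a cap. Thus
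\begin{equation}\label{local}
\|\Phi_a^*\tilde g-g\|_{L^\infty(X_a)}\le C\mu^{1/4}.
\end{equation}

\emph{Gluing.} Let $x\in X_a\cap X_b$ and $z_+=z_b$. A line through $-v_+$ meets the unit sphere in at most one other point, and $n\ge2$. We can therefore make two choices of $z_-\in Y_a$ for which the vectors $v_-+v_+$ are linearly independent, uniformly in $x$. By \eqref{limit} the same is true of the vectors $\tilde v_-+\tilde v_+$.

By \eqref{meet} and \eqref{focus}, the vector $D_0=\Phi_b(x)-\Phi_a(x)$ lies within $C(|D_0|^2+\mu^{1/2})$ of two uniformly transversal lines through the origin. Hence $|D_0|\le C(|D_0|^2+\mu^{1/2})$. As $D_0\to0$, this forces $|D_0|\le C\mu^{1/2}$. By interpolation, $\Phi_b-\Phi_a=O(\mu^{1/4})$ in $C^1$ on compact subsets of $X_a\cap X_b$.

Choose $\chi_a\in C_0^\infty(X_a)$ with $\sum\chi_a=1$ near $K$, and set $\Phi=\sum\chi_a\Phi_a$. By \eqref{local},
\[
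\|\Phi^*\tilde g-g\|_{L^\infty(K)}\le C\mu^{1/4}=Ch^{1/80}\le C\ve^{1/(160m)}.
\]
Finally, $\Phi$ converges to the embedding $\Phi_0$ in $C^1$ near $K$. It is therefore eventually an embedding of a fixed neighborhood of $K$.
\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Proposition~\ref{typical}]
Since $s>m+n$, the series converges absolutely in $C_b^m$ almost surely. Fix $L$ and $R$, and let $w$ be one of the test functions of Definition~\ref{rough}. It is supported in a period cell, and it satisfies $\|w\|\ge C^{-1}h^{n/20}$ and $\|\nabla w\|\le Ch^{-1}\|w\|$. By Parseval's identity, there is $k\in\Z^n$ with $|k|\le C/h$ such that $\int w\cos(k\cdot x)\,dx$ or $\int w\sin(k\cdot x)\,dx$ has modulus at least $C^{-1}h^n$.

So one of the variables $X_k,Y_k$ enters $\int Vw\,dx$ with a coefficient of modulus at least $C^{-1}h^{m+2n+1}$. We condition on all the other variables and use the bound on the density. This gives
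\[
\mathbb P\Big(\Big|\int Vw\,dx\Big|<h^{m+4n+2}\Big)\le Ch^{2n+1}.
\]
There are $O(h^{-2n})$ pairs $(y,\xi)$, so the condition fails at scale $h$ with probability $O(h)$. The Borel--Cantelli lemma, applied for each $(L,R)$, shows that $V$ is almost surely rough.

The rough functions form a Borel set. If $X_k,Y_k$ are uniform on $[-1,1]$, the law of $V-V_0$ has compact support in $C_b^m$. As $V_0$ is arbitrary, this proves prevalence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{example}]
We omit $g_0$ from the notation. Fix a nonzero $\phi\in C_0^\infty(K;[0,1])$. Let $q_*\in C_0^\infty(K)$ satisfy $|q_*|\le1$, and let $p=a\phi\cos(\lambda x_2)$ with $|a|\le1$. We claim that, uniformly in $a$,
\begin{equation}\label{flip}
\|\Lambda_{q_*+p}-\Lambda_{q_*-p}\|=O(\lambda^{-\infty}).
\end{equation}

After conjugation by $e^{-2t}$, the free forward solution operator is the Fourier multiplier
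\[
G=(\kappa^2+\xi_1^2)^{-1},\qquad\kappa=\big((2+i\tau)^2+|\xi'|^2\big)^{1/2},\qquad \xi'=(\xi_2,\dots,\xi_n).
\]
We have $\operatorname{Re}\kappa\ge2$, $\operatorname{Re}\kappa\operatorname{Im}\kappa=2\tau$ and $\|G\|\le1/4$. The Neumann series for the two potentials converge geometrically. Their difference consists of the terms $Gv_1G\cdots v_jG$, $v_i\in\{q_*,p\}$, in which $p$ occurs an odd number of times.

The kernel of $G$ in $x_1$ is $e^{-\kappa|x_1|}/(2\kappa)$. In the first and last factors we may multiply it by $\vartheta(\pm x_1)$, where $\vartheta$ is smooth, vanishes near $(-\infty,0]$ and equals $1$ on $[1,\infty)$. The symbols then become $O(|\kappa\pm i\xi_1|^{-\infty})$. Up to a total error $O(\lambda^{-\infty})$, we may thus restrict the incoming and outgoing frequencies by
\[
|\kappa^{\rm in}+i\xi_1^{\rm in}|\le\lambda^{1/4},\qquad|\kappa^{\rm out}-i\xi_1^{\rm out}|\le\lambda^{1/4}.
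\]
With the same error we discard the terms with $j>\log^2\lambda$, and truncate $q_*$ and $\phi$ to frequencies at most $\lambda^{1/8}$.

Each remaining term preserves $\tau$, changes $\xi_1$ by at most $\lambda^{1/4}$, and changes $\xi_2$ by at least $\lambda/2$. Hence $|\kappa^{\rm in}+\kappa^{\rm out}|\le3\lambda^{1/4}$. The two numbers lie in the same quadrant, so each is $O(\lambda^{1/4})$. This forces $\tau$ and both values of $\xi'$ to be $O(\lambda^{1/2})$, which is incompatible with the change in $\xi_2$. The remaining terms therefore vanish for large $\lambda$, and \eqref{flip} follows.

Now put $p_j=\lambda_j^{-j}\phi\cos(\lambda_jx_2)$. We choose $\lambda_j\ge2$, increasing so fast that the following holds for $j\ge1$: the norm in \eqref{flip}, with $q_*=\sum_{l<j}p_l$ and $p=p_j$, is at most $\lambda_j^{-j^2}$, and so is $\sum_{l>j}\|p_l\|_{L^\infty}$. Set $q=\sum_lp_l$ and $q_j=q-2p_j$. Then $q_j\to q$ in $C_0^\infty(K)$, and
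\[
\|q-q_j\|_{L^\infty(K)}\ge C^{-1}\lambda_j^{-j},\qquad\|\Lambda_q-\Lambda_{q_j}\|\le C\lambda_j^{-j^2}.\qedhere
\]
\end{proof}

\end{document}
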